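# Integers represented over the rationals by a binary cubic form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of positive integers up to $X$ that are sums of two rational cubes is $X/2+O(X/(\log X)^c)$ for an absolute constant $c>0$. More generally, we find an asymptotic formula for the number of integers up to $X$ represented over $\mathbb Q$ by any binary cubic form of nonzero discriminant. For a generic form, this number has order $X(\log X)^{-(4-\sqrt3)/6}(\log\log X)^{-1/2}$. For a cyclic form, exactly one third of the integers that are represented everywhere locally are represented.

The proofs rest on a multilinear estimate for Frobenius elements, which controls $\gg\log\log X$ successive Cassels–Tate pairings in any cubic twist family. For the lower bounds, and only there, we pass from Selmer classes to rational points by the $3$-converse theorem recently announced by OpenAI.

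## 1. Introduction

Landau showed in 1908 that the number of sums of two squares up to $X$ is asymptotic to a constant times $X/\sqrt{\log X}$. Bernays extended this to other irreducible binary quadratic forms. If the variables are allowed to be rational, the problem is a local one, by the Hasse–Minkowski theorem.

For a binary cubic form $f$, the curve $f(x,y)=n$ has genus one and may violate the Hasse principle. Much less has been known about
$$N_f(X):=\#\{1\le n\le X: n=f(x,y)\text{ for some }x,y\in\mathbb Q\}.$$

For $f=x^3+y^3$, Alpöge, Bhargava and Shnidman [ABS] proved that at least $2/21$ of integers are represented and at least $1/6$ are not. The expected density is $1/2$. Koymans and Smith [KS] raised the second proportion to $31.95\%$ and, assuming a $3$-converse theorem, the first to $47.92\%$. For irreducible $f$, the locally represented integers are counted in [ABS, §1.2], where it is asked how many of them are represented.

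In this paper we determine the asymptotic behaviour of $N_f(X)$ for every $f$ of nonzero discriminant.

### 1.1. Main results

Throughout, $c$ denotes a positive absolute constant whenever it appears in an exponent.

**Theorem 1.1.** *The number of positive integers $n\le X$ such that $n$ (resp. $n^2$) is a sum of two rational cubes is $X/2+O(X/(\log X)^c)$.*

**Theorem 1.2.** *Let $f$ be a binary cubic form over $\mathbb Q$ of nonzero discriminant.*

*(a) If $f$ is reducible, then $N_f(X)=X/2+O_f(X/(\log X)^c)$.*

*(b) If $f$ is irreducible, and $\operatorname{Disc}f$ or $-3\operatorname{Disc}f$ is a square, then for some $c_f>0$,*
$$N_f(X)\sim c_f\frac{X}{(\log X)^{2/3}}.$$

*(c) In all other cases, for some $c_f>0$,*
$$N_f(X)\sim c_f\frac{X}{(\log X)^{(4-\sqrt3)/6}\,(\log\log X)^{1/2}}.$$

**Theorem 1.3.** *Among the positive integers represented by $f$ everywhere locally, the proportion represented over $\mathbb Q$ is $1/2$ if $f$ is reducible, $1/3$ if $f$ has Galois group $C_3$, and $0$ if $f$ has Galois group $S_3$.*

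The reducible case follows from a statement about the cubic twist families $E_{d,n}:y^2=x^3+dn^2$.

**Theorem 1.4.** *Fix an integer $d\ne0$ and $r\in\{0,1\}$. The number of positive $n\le X$ such that $\operatorname{Sel}_{3^\infty}(E_{d,n}/\mathbb Q)$ has corank $r$ is $X/2+O_d(X/(\log X)^c)$. The same holds for $E_{d,n^2}$.*

To produce rational points we use the following result.

**Theorem 1.5** ([OA, Thm. 1.1] with $p=3$). *If $E$ is an elliptic curve over $\mathbb Q$ and $\operatorname{Sel}_{3^\infty}(E/\mathbb Q)$ has corank $r\le1$, then $E$ has rank $r$ and its Tate–Shafarevich group is finite.*

The paper [OA] is a recent preprint; [BT] gives an exposition that reproves some of its steps and quotes others. Our lower bounds for the number of represented integers depend on it. Theorem 1.4 and all our upper bounds do not. Without Theorem 1.5, the formulas in Theorem 1.2(b) and (c) still count the $n$ for which $f(x,y)=nz^3$ is locally soluble and has divisible class in the Tate–Shafarevich group.

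### 1.2. Related results

The idea of controlling higher Selmer groups by varying several prime factors of $n$ at once is due to Smith [Sm], as is the random model we compare with. His theorems do not apply to the families here, because their $\sqrt{-3}$-Selmer groups are typically large. Koymans and Smith [KS] overcame this for the first Cassels–Tate pairing with a trilinear large sieve. Proposition 4.3 is an estimate of the same shape in up to a constant times $\log\log X$ variables.

Our algebraic framework combines Koch's presentations of Galois groups [Ko] with the Fox calculus and the Milnor invariants of primes studied by Morishita [Mo]. Lemma 3.4 is a weak analogue of Milnor's cyclic symmetry; compare the higher Rédei reciprocity of Koymans and Pagano [KP1].

Following a distinguished class through all the pairings also occurs in the proof of Stevenhagen's conjecture [KP2]. Isogeny Selmer groups conditioned on the Tamagawa ratio were studied by Kane and Klagsbrun [KK]. Bartel and Morgan [BM] treat the Hasse principle for quadratic twists of genus one curves. The proportion $1/3$ in Theorem 1.3 agrees with Bhargava's prediction [Bh] for the family of all plane cubics.

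We do not obtain the power saving that is expected in Theorem 1.1. Our exponent $c$ is small, and the method says nothing about integers with few prime factors.

## 2. Sketch of the proofs of Theorems 1.1–1.4

**1. A matrix for the Selmer group.** We choose one presentation of a pro-$3$ Galois group that serves for all $n\le X$. The $3^\infty$-Selmer group of $E_{d,n}$ is then cut out by a matrix $J(n)$ of Fox derivatives over $\mathbb Z_3[\pi]$, where $\pi=\sqrt{-3}$. Once $J(n)\bmod\pi^k$ is fixed, the $k$-th Cassels–Tate pairing is an affine function of the next $\pi$-adic digit of $J(n)$.

**2. A multilinear estimate.** Let $k+2$ prime factors of $n$ vary. Modulo $\pi^k$, the matrix $J(n)$ is a sum of functions that each omit one of these primes. The next digit also contains a term involving all of them. Cauchy–Schwarz isolates this term and leaves sums of Hecke characters over fields of degree $O(9^k)$. The degrees are small enough to let $k$ grow like $\log\log X$.

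**3. The first Selmer group.** To choose the varying primes, we need every $\pi$-Selmer class, apart from the obvious ones, to ramify at many primes. A first moment computation shows that this usually holds.

**4. Irreducible forms.** The curve $f(x,y)=nz^3$ gives a class $\xi$ that is independent of $n$. It survives all the pairings with probability at most a constant times $\min(1,3^{-u(n)})$, where $3^{u(n)}$ is a ratio of isogeny Selmer groups. For generic $f$, the sum of $y^{u(n)}$ over locally represented $n\le X$ has order $X(\log X)^{-2/3+y/4+1/(12y)}$. The saddle point $y=1/\sqrt3$ gives the exponent in Theorem 1.2(c).

## 3. Selmer groups of cubic twists via a presentation of a Galois group

### 3.1. Notation

Fix $d\neq0$ and write $E_n=E_{d,n}$. Implied constants may depend on $d$ and $f$, and $X$ is large in terms of them.

Let $\zeta$ be a primitive cube root of unity, and put
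$$K=\mathbb Q(\zeta),\quad F=K(\sqrt d),\quad\Delta=\operatorname{Gal}(F/\mathbb Q),\quad\mathcal O=\mathbb Z_3[\zeta],\quad\pi=\sqrt{-3}.$$
Let $\chi$ and $\chi_d$ be the characters of $\Delta$ attached to $K$ and $\mathbb Q(\sqrt d)$, and set $\varepsilon^+=\chi_d$ and $\varepsilon^-=\chi\chi_d$. The group $\Delta$ acts on $H^1(F)=\operatorname{Hom}(G_F,\mathbb F_3)$. We write $\varepsilon_v$ for the character of an eigenvector $v$, and $V^\pm$ for the $\varepsilon^\pm$-eigenspace of a module $V$.

Let $M=E_1[3^\infty]\simeq\mathbb Q_3(\zeta)/\mathcal O$, and identify $M[\pi]$ with $\mathbb F_3$. The group $G_F$ acts on $M$ by a character $\psi$ with values in $1+\pi\mathcal O$. Then $E_n[3^\infty]$ is $M$ with the action
$$\rho_n=\psi\,\zeta^{t_n},$$
where $t_n\in H^1(F)$ is the Kummer character of $n$, up to a sign independent of $n$. The opposite sign gives the family $E_{d,n^2}$, and no argument below depends on the sign.

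Define $t=t(n)\in H^1(F)$ by $\rho_n\equiv\zeta^t\pmod{\pi^2}$. Since $F(E_n[3])=F(\sqrt[3]{4dn^2})$, both $t$ and $t_n$ have character $\chi$.

Given a form $f$, we scale its variables to make it integral and take $d=16\operatorname{Disc}f$. The curve $C_n:f(x,y)=nz^3$ is a torsor under $E_n$. Its three points with $z=0$ are the fixed points of $z\mapsto\zeta z$, so they form a torsor under $E_n[\pi]$. Hence the class of $C_n$ in $H^1(F,E_n)$ is the image of $\pm\xi$, where $\xi\in H^1(F)^+$ cuts out the splitting field of $f$ over $F$. We have $\xi\ne0$ exactly when $f$ is irreducible. If no form is given, we put $\xi=0$.

### 3.2. A random presentation

Fix a finite set $S_0$ of primes that contains those dividing $6d$, and such that the places above it generate the class group of $F$. Put $\mathcal S=S_0\cup\{p\le2X\}$.

For $S_0\subset S\subset\mathcal S$, consider the maximal pro-$3$ extension of $F$ unramified outside $S$. Let $P_S$ and $\Gamma_S$ be its Galois groups over $F$ and over $\mathbb Q$. We drop the subscript when $S=\mathcal S$, and fix a splitting $\Gamma=P\rtimes\Delta$.

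We use the following standard fact about coprime actions. Under a $\Delta$-equivariant surjection of pro-$3$ groups, an element satisfying $\delta(g)=g^{\varepsilon(\delta)}$ for all $\delta$ in a subgroup of $\Delta$ has a lift with the same property.

Let $\mathfrak p$ be a place of $F$ above $\mathcal S$. The maximal pro-$3$ quotient $P_\mathfrak p$ of $G_{F_\mathfrak p}$ has a minimal presentation with one relator $r_\mathfrak p$. For $\mathfrak p\mid S_0$, we fix such a presentation and a decomposition map $P_\mathfrak p\to P$.

For $p\in\mathcal S\setminus S_0$, let $\delta_p\in\Delta$ be the Frobenius of $p$. Choose a Frobenius element at $p$ in $\Gamma$ that fixes a cube root of $p$. After conjugation it has the form $\delta_p\sigma_p$ with $\sigma_p\in P^{\delta_p}$. Now conjugate it further by a *Haar-random* element of the centralizer of $\delta_p$, independently for each $p$.

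Let $\tau_p$ generate the corresponding inertia group, with $t_p(\tau_p)=1$, and let $\mathfrak p_0$ be the corresponding place of $F$. For $\mathfrak p=\delta\mathfrak p_0$, put
$$\sigma_\mathfrak p=\delta(\sigma_p),\qquad\tau_\mathfrak p=\delta(\tau_p)^{\chi(\delta)}.\tag{3.1}$$
These are well defined because $\delta_p(\tau_p)=\tau_p^{\chi(\delta_p)}$. They are the images of generators $\sigma,\tau$ of $P_\mathfrak p$, with relator $r_\mathfrak p=\sigma\tau\sigma^{-1}\tau^{-\chi(p)p}$. We have $t_p(\tau_\mathfrak p)=1$ and $t_p(\sigma_\mathfrak p)=0$.

An eigenvector $v$ satisfies
$$v(\tau_{\delta\mathfrak p})=(\chi\varepsilon_v)(\delta)\,v(\tau_\mathfrak p),\qquad v(\sigma_{\delta\mathfrak p})=\varepsilon_v(\delta)\,v(\sigma_\mathfrak p).\tag{3.2}$$
So $v$ can ramify at $p$ only if $\chi\varepsilon_v(\delta_p)=1$, and $v(\sigma_p)=0$ unless $\varepsilon_v(\delta_p)=1$.

Fix, independently of the random choices, lifts $g_i\in P$ of a minimal set of generators of $P_{S_0}$. We choose them so that $\delta(g_i)=g_i^{\pm1}$ for all $\delta\in\Delta$, and $t_p(g_i)=0$ for all $p\in\mathcal S\setminus S_0$.

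Let $\Phi$ be the free pro-$3$ group on the *letters* $g_i$ and $\tau_\mathfrak p$. The group $\Delta$ acts on it by the formulas above, and $\Phi\to P$ is equivariant. Lift each $\sigma_p$ to $\Phi^{\delta_p}$ *uniformly at random* and independently, and lift the $\sigma_\mathfrak p$ by (3.1). Lift the generators of $P_\mathfrak p$ for $\mathfrak p\mid S_0$ arbitrarily. We keep the same names for these lifts, so that $r_\mathfrak p\in\Phi$. Let $\Phi_S$ be the quotient of $\Phi$ obtained by killing the $\tau_\mathfrak p$ with $\mathfrak p\nmid S$.

**Lemma 3.1.** *The map $\Phi_S\to P_S$ is a minimal presentation, and its kernel $R_S$ is normally generated by the $r_\mathfrak p$ with $\mathfrak p\mid S$. Moreover, $\prod_\mathfrak p r_\mathfrak p^{\pm1}\in R^3[R,\Phi]$ for suitable signs.*

*Proof.* The letters generate $P_S$. The $S$-class group of $F$ is trivial, so $H^1(P_S,\mathbb F_3)$ is the group of $S$-units modulo cubes. Its dimension grows by one with each place, which gives minimality.

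For the same reason, $H^2(P_S,\mathbb F_3)$ injects into the Brauer group of the ring of $S$-integers [NSW, 8.3.11]. It therefore injects into $\bigoplus_{\mathfrak p\mid S}H^2(P_\mathfrak p,\mathbb F_3)$, with image in the kernel of the sum of the invariants. Now $H^2(P_S,\mathbb F_3)$ is dual to $R_S/R_S^3[R_S,\Phi_S]$, compatibly with the local presentations. Both assertions follow by duality. ∎

### 3.3. The Cassels–Tate pairings

For $n\le X$, let $S(n)=S_0\cup\{p:3\nmid v_p(n)\}$. We assume $S(n)\neq S_0$, so that $t\neq0$.

For $\mathfrak p\mid S(n)$, let $Z_\mathfrak p(n)$ be the module of cocycles $P_\mathfrak p\to E_n[3^\infty]$ with class in $E_n(F_\mathfrak p)\otimes\mathbb Q_3/\mathbb Z_3$. We record a cocycle by its values on the generators. This $\mathcal O$-module is divisible, and it depends only on the class of $n$ in $\mathbb Q_p^\times/\mathbb Q_p^{\times3}$. For $\mathfrak p\nmid S_0$ it consists of the coboundaries, so it is defined by
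$$c(\sigma_\mathfrak p)=\frac{\rho_n(\sigma_\mathfrak p)-1}{\rho_n(\tau_\mathfrak p)-1}\,c(\tau_\mathfrak p).\tag{3.3}$$

A cocycle $c:\Phi_{S(n)}\to E_n[3^\infty]$ may be prescribed freely on the letters $z$. It then satisfies $c(s)=\sum_z\rho_n(\partial s/\partial z)\,c(z)$, where $\partial s/\partial z\in\mathbb Z_3[[\Phi]]$ is the Fox derivative. Define
$$J(n)=\big(\rho_n(\partial s/\partial z)\big)_{s,z},\qquad Z(n)=\Big\{c:J(n)c\in\prod_{\mathfrak p\mid S(n)}Z_\mathfrak p(n)\Big\}.$$
Here $s$ runs over the lifted generators of the $P_\mathfrak p$ with $\mathfrak p\mid S(n)$, and $z$ over the letters of $\Phi_{S(n)}$.

By Lemma 3.1, elements of $Z(n)$ descend to $P_{S(n)}$. Hence $\operatorname{Sel}_{3^\infty}(E_n/F)$ is the quotient of $Z(n)$ by the coboundaries. The coboundaries form a divisible submodule with $\pi$-torsion $\langle t\rangle$. Put
$$V_k=\pi^{k-1}\big(Z(n)[\pi^k]\big)\subset H^1(F),$$
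and let $\overline V_k$ be the image of $V_k^+\oplus V_k^-$ in $V_k/\langle t\rangle$.

For $e=(e_\mathfrak p)\in\prod_{\mathfrak p\mid S(n)}H^1(F_\mathfrak p,\mathbb F_3)$ and $w\in V_1$, write $\langle e,w\rangle=\sum_\mathfrak p\operatorname{inv}_\mathfrak p(e_\mathfrak p\cup w)\in\mathbb F_3$. For $\mathfrak p\nmid S_0$, the summand is
$$\pm\big(e_\mathfrak p(\sigma_\mathfrak p)w(\tau_\mathfrak p)-e_\mathfrak p(\tau_\mathfrak p)w(\sigma_\mathfrak p)\big).\tag{3.4}$$
The sign depends only on $\delta_p$, because the basis dual to $\tau_\mathfrak p,\sigma_\mathfrak p$ consists of $t_p$ and an unramified character.

Given $v,w\in V_k$, choose $c$ with $\pi^kc=v$ and $\pi c\in Z(n)$. Choose $c_{\rm loc}\in\prod Z_\mathfrak p(n)$ with $\pi c_{\rm loc}=\pi J(n)c$. Set
$$B_k(v,w)=\langle J(n)c-c_{\rm loc},\,w\rangle.\tag{3.5}$$

**Lemma 3.2.** *The pairing $B_k$ on $V_k$ is well defined and $(-1)^k$-symmetric, with kernel $V_{k+1}$. Eigenvectors $v,w$ are orthogonal unless $\varepsilon_v\varepsilon_w=\chi^{k-1}$. The corank of $\operatorname{Sel}_{3^\infty}(E_n/\mathbb Q)$ is $\lim_k\dim\overline V_k$.*

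*Proof.* Locally, $c$ differs from $c_{\rm loc}$ by a homomorphism to $\mathbb F_3$. So $c$ kills every $r_\mathfrak p$ and is a global cocycle. Up to sign, (3.5) is then the usual formula for the Cassels–Tate pairing of $\pi c$ with $w$; see [Mi, §I.6] or [MS].

That pairing on $\operatorname{Sel}=\operatorname{Sel}_{3^\infty}(E_n/F)$ is alternating and $\Delta$-invariant. Its kernel is the divisible part, and the adjoint of $\pi$ is $-\pi$. Also $V_k/\langle t\rangle=\pi^{k-1}(\operatorname{Sel}[\pi^k])$ and $\delta\pi=\chi(\delta)\pi\delta$. These facts give the assertions about $B_k$.

The corank over $\mathbb Q$ equals the $\mathcal O$-corank of $\operatorname{Sel}^{\operatorname{Gal}(F/K)}$. As $\Delta$ acts on $E_n[\pi]$ by $\chi_d$, this summand corresponds to the eigenspaces $\varepsilon^\pm$. ∎

So for odd $k$, the form $B_k$ gives an alternating form on each of $\overline V_k^+$ and $\overline V_k^-$. For even $k$, it gives a pairing between them. We call such a datum a *form of type $k$*.

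Call a prime $p\notin S_0$ *allowed* if $\xi$ is locally trivial at $p$. Let $\mathcal L$ be the set of positive integers represented by $f$ everywhere locally. Put $u(n)=\dim V_1^+-\dim V_1^-$ and $\mathcal G=\prod_{p\in S_0}\mathbb Q_p^\times/\mathbb Q_p^{\times3}$.

**Lemma 3.3.** *(a) We have $n\in\mathcal L$ if and only if $\xi\in V_1$. This amounts to a condition on the class of $n$ in $\mathcal G$, together with the condition that every $p\in S(n)\setminus S_0$ be allowed.*

*(b) There is a function $u_0$ on $\mathcal G$ such that*
$$u(n)=u_0(n)-\sum_{p\in S(n)\setminus S_0,\ p\equiv2\,(3)}\chi_d(p).$$

*(c) Let $f$ be irreducible. If $f$ represents $n$, then $\xi\in V_k$ for all $k$. If $\overline V_k=\langle\xi\rangle$ for some $k$, then $f$ represents $n$.*

*Proof.* Since $|\Delta|$ is prime to $3$, the spaces $V_1^+$ and $V_1^-$ are the Selmer groups over $\mathbb Q$ of the $3$-isogeny $E_n\to E_{-27d,n}$ and of its dual. Part (a) follows from this and (3.3).

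The Greenberg–Wiles formula [NSW, 8.7.9] expresses $u(n)$ as a constant plus a sum over places. The term at $p$ is the dimension of the local condition minus $\dim E_n[\pi](\mathbb Q_p)$. It vanishes for $p\notin S(n)$. For $p\in S(n)\setminus S_0$, it equals $1_{\chi\chi_d(p)=1}-1_{\chi_d(p)=1}$ by (3.2) and (3.3). This gives (b).

If $C_n$ has a rational point, then $\xi$ maps into the divisible group $E_n(F)\otimes\mathbb Q_3/\mathbb Z_3$, so it lies in every $V_k$. Conversely, suppose $\overline V_k=\langle\xi\rangle$. Every form of any type on a line vanishes, so $\overline V_j=\langle\xi\rangle$ for all $j\ge k$. Thus the corank is $1$, and the class of $C_n$ is divisible in the Tate–Shafarevich group. By Theorem 1.5 this class is trivial. A rational point of $C_n$ has $z\neq0$, since $f$ is irreducible. ∎

### 3.4. Cyclic symmetry

Identify $\mathbb F_3[[\Phi]]$ with the ring of noncommutative power series in the variables $z-1$, and let $I$ be its augmentation ideal. For a word $W$ in the letters, let $\mu(W;s)$ be its coefficient in $s$. The *Milnor invariant* of places $\mathfrak p_1,\dots,\mathfrak p_m$ above distinct primes outside $S_0$ is
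$$[\mathfrak p_1,\dots,\mathfrak p_m]=\mu(\tau_{\mathfrak p_1}\cdots\tau_{\mathfrak p_{m-1}};\sigma_{\mathfrak p_m}).$$
We call a function of $m$ variables *lower* if it is independent of at least one of them.

**Lemma 3.4.** *Let $m\ge2$. The invariant $[\mathfrak p_2,\dots,\mathfrak p_m,\mathfrak p_1]$ is determined by $[\mathfrak p_1,\dots,\mathfrak p_m]$ and the values of $O_m(1)$ lower functions with values in $\mathbb F_3$.*

*Proof.* Let $\mathfrak r$ be the closed ideal generated by the elements $r_\mathfrak p-1$, which lie in $I^2$. The map $r\mapsto r-1$ is a homomorphism $R\to\mathfrak r/(I\mathfrak r+\mathfrak rI)$ that kills $R^3[R,\Phi]$. So Lemma 3.1 gives an identity
$$\sum_\mathfrak p\pm(r_\mathfrak p-1)=\sum_{W,\mathfrak p,W'}\alpha(W,\mathfrak p,W')\,W\,(r_\mathfrak p-1)\,W',$$
where $W$ and $W'$ are monomials, not both empty. Fix one such identity, and compare the coefficients of $\tau_{\mathfrak p_1}\cdots\tau_{\mathfrak p_m}$.

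If $\mathfrak p\nmid S_0$, then every word occurring in $r_\mathfrak p-1$ contains $\tau_\mathfrak p$. So only the $\mathfrak p_i$ and the places above $S_0$ contribute.

On the right we obtain $O_m(1)$ products $\alpha(W,\mathfrak p,W')\,\mu(W'';r_\mathfrak p)$. Here $WW''W'$ is our word, $2\le|W''|<m$, and either $\mathfrak p\mid S_0$ or $\tau_\mathfrak p$ occurs in $W''$. Both factors are lower.

On the left, $r_\mathfrak p-1$ is a power series without linear terms in the elements $s-1$, where $s$ runs over the generators of $P_\mathfrak p$. Its coefficient is therefore a polynomial, depending only on $\mathfrak p$, in the $\mu(W'';s)$ for proper subwords $W''$. For $\mathfrak p\nmid S_0$, the quadratic part of the series is $(\sigma-1)(\tau-1)-(\tau-1)(\sigma-1)$. So the left side gives
$$\pm[\mathfrak p_1,\dots,\mathfrak p_m]\pm[\mathfrak p_2,\dots,\mathfrak p_m,\mathfrak p_1]$$
plus a polynomial in $O_m(1)$ lower functions. Each sign depends on a single place. ∎

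## 4. A multilinear estimate for Frobenius elements

Put $L=\log\log X$, and fix a nontrivial character $\mathrm e:\mathbb F_3\to\mathbb C^\times$. Let $\eta>0$ be a small absolute constant, to be chosen in §5.

### 4.1. Sums over one prime

We use the prime number theorem in the following form [IK, Thms. 5.13 and 5.35].

**Lemma 4.1.** *Let $\vartheta$ be a character of $G_\mathbb Q$ of conductor $Q$, induced from a non-real linear character of finite order of a field of degree at most $D$. Then*
$$\sum_{p\le Y}\vartheta(\operatorname{Frob}_p)\ll Y(D\log QY)^{O(1)}\exp\Big(\frac{-c\log Y}{D^5(\sqrt{\log Y}+\log Q)}\Big).$$

Below, $\mathbb E$ denotes expectation over the random choices of §3.2.

**Lemma 4.2.** *Let $\delta\in\Delta$, $S_0\subset S\subset\mathcal S$ and $Y\le X$. Suppose that*
$$\log Y\ge\tfrac12(\log X)^\eta,\qquad\sum_{p\in S}\log p\le(\log Y)(\log X)^{-\eta/2}.$$
*Let $H\subset\Phi_S$ be an open, normal, $\Delta$-stable subgroup of index $D\le(\log X)^{\eta/100}$. Let $\varphi:\Phi_S\to\mathbb F_3$ be continuous and not identically zero on $H^\delta$, with $\varphi(hs)=\varphi(h)+\varphi(s)$ for all $h\in H$ and $s\in\Phi_S$. Then, summing over primes $b$,*
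$$\mathbb E\,\Big|\sum_{Y<b\le2Y,\ \delta_b=\delta}\mathrm e(\varphi(\sigma_b))\Big|\ll Y\exp\big(-(\log X)^{\eta/3}\big).$$

*Proof.* Condition on the conjugating elements at the primes in $S$. This fixes $\Phi_S\to P_S$, and the summands become independent. At a cost of $O(\sqrt Y)$, we may replace each summand by its mean.

Define a $\delta$-invariant homomorphism $\theta:H\to\mathbb F_3$ by $\theta(h)=\frac12(\varphi(h)+\varphi(\delta(h)))$. It agrees with $\varphi$ on $H^\delta$, so it is nonzero. For $s\in P_S^\delta$, let $A(s)$ be the average of $\mathrm e(\varphi)$ over the lifts of $s$ to $\Phi_S^\delta$.

If $\theta$ is nonzero on $R_S\cap H$, then it is nonzero on $(R_S\cap H)^\delta$. In that case $A=0$ and we are done. Otherwise $\theta$ descends to the image $\overline H$ of $H$ in $P_S$, and
$$A(hs)=\mathrm e(\theta(h))A(s)\qquad(h\in\overline H^\delta).\tag{4.1}$$

Let $\Gamma'=P'\rtimes\Delta$ be the quotient of $\Gamma_S$ by the intersection of the conjugates of $\ker\theta$. We now work in this finite group, in which $\overline H$ is elementary abelian of index at most $4D$. The function $A$ descends to $P'^\delta$.

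Every element of $\delta P'$ is conjugate to some $\delta s$ with $s\in P'^\delta$, and $s$ is unique up to conjugation by the centralizer of $\delta$. So the mean of $\mathrm e(\varphi(\sigma_b))$ is $A^\natural(\operatorname{Frob}_b)$ for a class function $A^\natural$ supported on $\delta P'$. Its value at $\delta s$ is the average of $A$ over those conjugates of $s$.

The inner product of $A^\natural$ with an irreducible character $\vartheta$ has absolute value at most $1$. It equals $|\Delta|^{-1}$ times the average of $A(s)\overline{\vartheta(\delta s)}$ over $P'^\delta$.

Decompose the representation of $\vartheta$ into eigenspaces for $\overline H$. Only eigencharacters fixed by $\delta s$ contribute to $\vartheta(\delta s)$. These are fixed by $\delta$, which is a power of $\delta s$. Replace $s$ by $hs$ and average over $h\in\overline H^\delta$. By (4.1), only the eigencharacter $\mathrm e(\theta)$ survives. Thus $A^\natural$ involves only constituents of $\operatorname{Ind}_{\overline H}^{\Gamma'}\mathrm e(\theta)$, and their degrees sum to at most $4D$.

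The group $\Gamma'$ is supersolvable, so each such $\vartheta$ is induced from a linear character $\lambda$. If $\lambda$ were real, then $\vartheta|_{P'}$ would contain the trivial character. This is impossible, because $\vartheta|_{\overline H}$ is a sum of conjugates of $\mathrm e(\theta)$.

The exponent of $\Gamma'$ is at most $6D$, so $\lambda$ cuts out a field of degree at most $24D^2$, unramified outside $S$. Hensel's bound for discriminants shows that the conductor $Q$ of $\vartheta$ satisfies $\log Q\ll D^3\sum_{p\in S}\log p$. Lemma 4.1 now gives the result. ∎

### 4.2. Sums over many primes

For $v\in\operatorname{Hom}(\Phi,\mathbb F_3)$, put $\partial_vs=\sum_zv(z)\,\partial s/\partial z\in\mathbb F_3[[\Phi]]$. We extend continuous functions $\Phi\to\mathbb F_3$ linearly to $\mathbb F_3[[\Phi]]$. For distinct primes $q_l$, the shuffle relations give
$$(t_{q_1}\cdots t_{q_j})(\partial s/\partial z)=\sum\mu(\tau_{\mathfrak q_1}\cdots\tau_{\mathfrak q_j}z;s).\tag{4.2}$$
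The sum is over all ways to choose one place above each $q_l$ and to order the chosen places.

We consider functions $\Theta$ of $m$ primes $\mathbf q=(q_1,\dots,q_{m-1})$ and $b$, each with prescribed Frobenius in $\Delta$. Prescribe characters $\varepsilon_v,\varepsilon_w$ with $\varepsilon_v\varepsilon_w=\chi^{k-1}$. Prescribe nonzero values $w(\tau_\mathfrak b)$ for $\mathfrak b\mid b$, subject to (3.2). Put
$$\Theta(\mathbf q,b)=\sum_{\mathfrak b\mid b}w(\tau_\mathfrak b)\,\varphi_\mathbf q(\sigma_\mathfrak b)+\Theta',$$
where $\varphi_\mathbf q$ and $\Theta'$ are of one of the following two kinds.

**(I)** Here $m=k+2$ with $1\le k\le\eta L/500$, and $\Theta'=0$. We prescribe values $v(\tau_\mathfrak q)$ at the places above the $q_l$, subject to (3.2). We require that two of these values, at places above different primes, be distinct. Let $v_j$ be the character of $\Phi$ that takes the prescribed values above $q_j$ and vanishes on all other letters. Then
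$$\varphi_\mathbf q(s)=\sum_j\Big(\prod_{l\ne j}t_{q_l}\Big)(\partial_{v_j}s).$$

**(II)** Here $m=k+1$ with $1\le k\le k_0$, where $k_0$ is any fixed integer on which constants may depend. We take $v=\xi\ne0$ and
$$\varphi_\mathbf q(s)=\Big(\prod_lt_{q_l}\Big)(\partial_\xi s).$$
The term $\Theta'$ is any linear combination of Milnor invariants of the $m$ primes whose last entry lies above $b$.

**Proposition 4.3.** *The choices in §3.2 can be made so that the following holds for every such $\Theta$. Let $Y_1,\dots,Y_m\le X$ be powers of $2$ such that, for $l<m$,*
$$\log Y_l\ge\tfrac12(\log X)^\eta,\qquad\log Y_m\ge\tfrac12(\log X)^\eta\log Y_l.$$
*Let $a(\mathbf q,b)$ be any product of lower functions bounded by $1$. Then*
$$\sum a(\mathbf q,b)\,\mathrm e(\Theta(\mathbf q,b))\ll Y_1\cdots Y_m\exp\big(-(\log X)^{\eta/4}\big),$$
*where the sum is over distinct primes $q_l\in(Y_l,2Y_l]$ and $b\in(Y_m,2Y_m]$ with the prescribed Frobenius elements.*

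*Proof.* Apply Cauchy–Schwarz once for each $q_l$, as for the Gowers box norm. This removes $a$. It bounds the $2^{m-1}$-th power of the absolute value of the average by
$$\operatorname*{avg}_{\mathbf q^0,\mathbf q^1}\Big|\operatorname*{avg}_b\mathrm e\Big(\sum_{\iota\in\{0,1\}^{m-1}}(-1)^{|\iota|}\Theta(\mathbf q^\iota,b)\Big)\Big|,\tag{4.3}$$
where $\mathbf q^\iota=(q_l^{\iota_l})_l$. Pairs $(\mathbf q^0,\mathbf q^1)$ with a repeated prime contribute $O(\exp(-(\log X)^{\eta/2}))$.

Fix any other pair, and let $S$ consist of $S_0$ and these $2m-2$ primes. By (3.1), the alternating sum equals $\varphi(\sigma_b)$ for a function $\varphi$ on $\Phi_S$. We check the hypotheses of Lemma 4.2 with $\delta=\delta_b$.

Let $H_0=\{s\in\Phi_S:s-1\in I^{k+1}\}$.

- In case (I), let $H\supset H_0$ be the common kernel of the $t_q$ with $q\in S\setminus S_0$. It has index $9^{k+1}$. The rule $\partial(hs)=\partial h+h\,\partial s$ gives $\varphi(hs)=\varphi(h)+\varphi(s)$.
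- In case (II), take $H=H_0$, which has bounded index. The same identity holds, because $hs\equiv s+(h-1)\pmod{I^{k+2}}$ and $\varphi$ involves only words of length at most $k+1$.

It remains to show that $\varphi$ is nonzero on $H_0^\delta$. On $H_0$ the term $\Theta'$ contributes nothing. By (4.2), $\varphi_\mathbf q$ is given on $H_0$ by a linear form on
$$I^{k+1}/I^{k+2}=(I/I^2)^{\otimes(k+1)},$$
of character $\chi^k\varepsilon_v=\chi\varepsilon_w$. By (3.2), all the places $\mathfrak b\mid b$ therefore contribute equally. Moreover $\chi\varepsilon_w(\delta)=1$, since $w(\tau_\mathfrak b)\neq0$. So $\varphi|_{H_0}$ is a $\delta$-invariant homomorphism, equal to $\pm\sum_\iota(-1)^{|\iota|}\varphi_{\mathbf q^\iota}$. It suffices to show that this homomorphism is nonzero.

In a commutative quotient of $\mathbb F_3[[\Phi]]$, we have $\partial[x,y]=(x-1)\partial y-(y-1)\partial x$. Choose a letter $\tau_l$ above each $q_l^0$.

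- In case (I), choose and number them so that $v(\tau_1)\ne v(\tau_2)$, and take $s=[\tau_{k+1},[\dots,[\tau_2,\tau_1]]]$. Then $\varphi_{\mathbf q^0}(s)=v(\tau_1)-v(\tau_2)$.
- In case (II), choose $i$ with $\xi(g_i)\ne0$, and take $s=[\tau_k,[\dots,[\tau_1,g_i]]]$. Then $\varphi_{\mathbf q^0}(s)=\xi(g_i)$.

In both cases $s\in H_0$. Also $\varphi_{\mathbf q^\iota}(s)=0$ for $\iota\ne0$, because $s$ involves no letter above any $q_l^1$. Hence $\varphi(s)\neq0$.

By Lemma 4.2, the expectation of (4.3) is $\ll(\log X)\exp(-(\log X)^{\eta/3})$. There are $\exp(O(L^2))$ choices of $\Theta$ and the $Y_l$. So for some outcome of the random choices, every expression (4.3) is at most $\exp(-\frac12(\log X)^{\eta/3})$. Finally, we extract the root, using $2^m\le(\log X)^{\eta/500}$. ∎

We fix such an outcome from now on.

### 4.3. Exponential sums for the Cassels–Tate pairings

The *level* of a prime $p$ is $h(p)=\lfloor\log\log p\rfloor$. We call $p$ *large* if $h(p)\ge\eta L$. We say that $p$ is *far above* $q$ if $h(p)>h(q)+\eta L+1$. A quantity is *negligible* if it is $O_A(X/(\log X)^A)$ for every $A$.

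Let $\mathcal N$ be the set of $n\le X$ that have $S(n)\ne S_0$, have at most $L^2$ distinct prime factors, and are not divisible by the square of a large prime. Its complement in $[1,X]$ has negligible size. The *primes of $n$* are those in $S(n)\setminus S_0$, listed in increasing order.

The *$k$-profile* of $n\in\mathcal N$ consists of:

1. the class of $n$ in $\mathcal G$;
2. for each prime $p$ of $n$, the data $\delta_p$, $h(p)$, $v_p(n)\bmod3$, and $\psi(\sigma_\mathfrak p)\bmod\pi^{k+2}$ for $\mathfrak p\mid p$;
3. the matrix $J(n)\bmod\pi^k$.

We identify a profile $\Pi$ with the set of $n$ that have it. Across $\Pi$, we identify primes by their positions in the list, and characters by their values on the letters.

The matrix $J(n)\bmod\pi$ gives the values of any character on the local generators. Hence a $k$-profile determines $\rho_n(\sigma_\mathfrak p)\bmod\pi^{k+2}$, and so it determines all the groups $Z_\mathfrak p(n)[\pi^{k+1}]$. It therefore determines $t$ and the $\Delta$-modules $V_1,\dots,V_k$.

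For $n,n_*\in\Pi$, we may use the same $c$ and $c_{\rm loc}$ in (3.5). This gives
$$B_k^{(n)}(v,w)-B_k^{(n_*)}(v,w)=\big\langle\pi^{-k}(J(n)-J(n_*))\,v,\ w\big\rangle.\tag{4.4}$$

**Proposition 4.4.** *Let $\Pi$ be a $k$-profile, and let $v,w\in V_k$ be eigenvectors with $\varepsilon_v\varepsilon_w=\chi^{k-1}$. Let $q_1,\dots,q_{m-1},b$ be distinct large primes of $\Pi$, with $b$ far above the others. Suppose that $w$ is ramified at $b$ and unramified at every $q_l$. Assume one of the following.*

*(I) We have $m=k+2$ and $k\le\eta L/500$, and $v(\tau_\mathfrak q)\ne v(\tau_{\mathfrak q'})$ for some places above two different $q_l$. The function $B'$ is a linear combination of values $B_k(v',w')$, with $v'$ and $w'$ unramified at every $q_l$.*

*(II) We have $m=k+1$ and $k\le k_0$, with $v=\xi\ne0$ and $B'=0$.*

*Then*
$$\sum_{n\in\Pi}\mathrm e\big(B_k(v,w)+B'\big)\ll X\exp\big(-(\log X)^{\eta/5}\big).$$

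*Proof.* Choose an additive character $\Psi$ of $\mathcal O/\pi^{k+1}$ with $\Psi(\pi^kx)=\mathrm e(x)$. By (4.4), the summand is a constant times $\Psi(\Lambda(J(n)))$, where $\Lambda$ is a linear form in the matrix entries with coefficients in $\{0,\pm1\}$. By (3.4), the coefficient of the entry $(\sigma_\mathfrak p,z)$ is congruent modulo $3$ to $\pm w(\tau_\mathfrak p)v(z)$, plus the corresponding terms from $B'$. The rows $\tau_\mathfrak p$ of $J(n)$ are constant.

Write $n=n_0p_1\cdots p_m$, where $(p_1,\dots,p_m)=(\mathbf q,b)$, and fix $n_0$. We have
$$\rho_n=\rho_{n_0}\sum_{A\subset\{1,\dots,m\}}\ \prod_{l\in A}(\zeta^{t_{p_l}}-1).$$
This writes the entry $(s,z)$ of $J(n)$ as a sum over $A$. The term indexed by $A$ is congruent to
$$(\zeta-1)^{|A|}\Big(\prod_{l\in A}t_{p_l}\Big)(\partial s/\partial z)\pmod{\pi^{|A|+1}}.$$
The term itself depends only on the $p_l$ with $l\in A$, and on the primes beneath $s$ and $z$.

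In case (I), a term that is not lower has $|A|\ge k$. Equality requires $s$ and $z$ to lie above two different $p_l$. Hence $J(n)\bmod\pi^k$ is a sum of lower functions. By the hypotheses on ramification, $\Psi(\Lambda(J(n)))$ is $\mathrm e(\pm\Theta)$ times a product of lower functions, with $\Theta$ of kind (I).

We detect conditions 1 and 3 of the profile by averaging over characters. Each character gives a product of lower functions. Condition 2, the ordering of the primes, and the conditions $p_l\nmid n_0$ are also products of lower functions. We detect $n\le X$ by an integral of $n^{iy}$ against a measure of total mass $O(\log X)$, using [IK, Lemma 13.11].

Now apply Proposition 4.3 to each dyadic box with $n_0Y_1\cdots Y_m\le X$. There are $\exp(O(L^2))$ boxes, and summing over $n_0$ gives the bound.

In case (II), the form $\Lambda$ involves only the columns $g_i$. The terms in these columns that are not lower, and are nonzero modulo $\pi^{k+1}$, have $|A|=k$ and $s$ above some $p_l$. So $\Psi(\Lambda(J(n)))$ has the same shape as before, with $\Theta$ of kind (II) and $\Theta'=0$.

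However, $J(n)\bmod\pi^k$ now contains terms with $|A|=k-1$ that are not lower. By (4.2), they are combinations of Milnor invariants of $p_1,\dots,p_m$. By Lemma 3.4, they are determined by $O_k(1)$ lower functions together with the Milnor invariants whose last entry lies above $b$. Split the sum into $O_k(1)$ parts according to all these values, and detect the values by characters. This introduces only lower factors and a term $\Theta'$. We conclude as before. ∎

The number of profiles, and of vectors and forms on their spaces $V_k$, is $\exp(L^{O(1)})$. The sum of all the errors arising from Proposition 4.4 is therefore negligible, and we use this without further comment.

## 5. Isogeny Selmer classes usually ramify at many primes

### 5.1. Weights

For $y\in\mathbb C^\times$, define a multiplicative function $G_y$ as follows. If $p\in S_0$ or $3\mid j$, put $G_y(p^j)=1$. Otherwise put
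$$G_y(p^j)=\begin{cases}0&\text{if $p$ is not allowed},\\1&\text{if $p$ is allowed and }p\equiv1\ (3),\\y^{-\chi_d(p)}&\text{if $p$ is allowed and }p\equiv2\ (3).\end{cases}$$
By Lemma 3.3, we have $y^{u(n)}=y^{u_0(n)}G_y(n)$ on $\mathcal L$.

If $f$ is irreducible, then all primes with $\chi_d(p)=-1$ are allowed, as are one third of the primes with any other given $\delta_p$. Let $\kappa(y)$ be the mean of $G_y$ on the primes. We distinguish four cases and choose a number $y_0$ in each.

| Case | $\kappa(y)$ | $y_0$ | $\kappa:=\kappa(y_0)$ |
|---|---|---|---|
| reducible: $\xi=0$ | (not needed) | $1$ | $1$ |
| cyclic: $\xi\ne0$, $d$ a square | $\frac16+\frac1{6y}$ | $1$ | $\frac13$ |
| pure: $\xi\ne0$, $-3d$ a square | $\frac16+\frac y2$ | $\frac13$ | $\frac13$ |
| generic: $\xi\neq0$, $F\ne K$ | $\frac13+\frac y4+\frac1{12y}$ | $\frac1{\sqrt3}$ | $\frac{2+\sqrt3}6$ |

Put $G=G_{y_0}$ and $X_\kappa=X(\log X)^{\kappa-1}$. Let $\kappa_\delta$ be the contribution to $\kappa$ of the primes with $\delta_p=\delta$.

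In the first three cases, the $\kappa_\delta$ are all equal. In the generic case $\kappa_1=\frac1{12}$, and the others are $\frac14$, $\frac1{4\sqrt3}$ and $\frac1{4\sqrt3}$. So we always have $\kappa_\delta\ge\kappa_1\ge\frac1{12}$.

We use the standard bound [Te, §III.3.5]
$$\sum_{n\le Y}g(n)\ll\frac Y{\log2Y}\exp\Big(\sum_{p\le Y}\frac{g(p)}p\Big),\tag{5.1}$$
valid for multiplicative $g\ge0$ that are bounded on prime powers.

**Lemma 5.1.** *Let $f$ be irreducible. Uniformly for $\frac13\le|y|\le1$,*
$$T(X,y):=\sum_{n\le X,\ n\in\mathcal L}y^{u(n)}=X(\log X)^{\kappa(y)-1}\big(C(y)+O(1/\log X)\big),$$
*where $C$ is continuous, and $C(y)>0$ for real $y>0$.*

*Proof.* By Lemma 3.3, the summand is a linear combination of the multiplicative functions $\lambda G_y$, with $\lambda$ a character of $\mathcal G$. Away from $S_0$, each $\lambda$ is a Dirichlet character of order dividing $3$.

If $\lambda$ is trivial on the allowed primes, then $\lambda G_y$ has mean $\kappa(y)$ on the primes. Otherwise the field of $\lambda$ is linearly disjoint from the splitting field of $f$ over $F$, and the mean is $0$. In both cases the Chebotarev density theorem saves any power of the logarithm.

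Under these hypotheses, [GK, Thm. 1] says that a divisor-bounded multiplicative function of mean $\kappa'$ has sum $X(\log X)^{\kappa'-1}(C'+O(1/\log X))$. Here $C'$ is the usual Euler product divided by the gamma function at $\kappa'$. This gives the formula.

For positivity, fix $n_1\in\mathcal L$. Keep only the terms $n=n_1m$, where $m$ is composed of allowed primes and is trivial in $\mathcal G$. The same theorem shows that these contribute $\gg X(\log X)^{\kappa(y)-1}$, since every $\lambda$ giving a main term equals $1$ on the allowed primes. ∎

### 5.2. The Chebotarev density theorem for almost all $n$

Put $T_0=\exp((\log X)^{\eta/2})$. Call a nonzero $\theta\in H^1(F)$ *bad* if its conductor has norm greater than $T_0$, and its $L$-function has a zero with real part greater than $1-10^{-9}$ and height at most $T_0$. Call $n$ *exceptional* if some bad $\theta$ is unramified outside $S(n)$.

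**Lemma 5.2.** *The number of exceptional $n\le X$ is negligible. Suppose $n\le X$ is not exceptional. Let $\vartheta$ be an irreducible character of $\Gamma_{S(n)}$ whose representation is nontrivial on $P_{S(n)}$ but trivial on its Frattini subgroup. Then*
$$\sum_{p\le Y}\vartheta(\operatorname{Frob}_p)\ll Y\exp\big(-(\log X)^{\eta/3}\big)\qquad\text{for }\exp((\log X)^\eta)\le Y\le X.$$

*Proof.* By [TZ, Thm. 1.2], the Hecke $L$-functions over $F$ of finite order and conductor at most $Q$ have, in total, $\ll(QT_0^4)^{10^7(1-\sigma)}$ zeros of real part greater than $\sigma$ and height at most $T_0$. So $O(Q^{1/20})$ bad characters have conductor at most $Q$.

A cubic character of conductor $Q$ is unramified outside $S(n)$ for only $O(XQ^{-1/4})$ values of $n\le X$. Summing dyadically, there are $O(XT_0^{-1/5})$ exceptional $n$.

The character $\vartheta$ lies over some nonzero $\theta\in H^1(P_{S(n)},\mathbb F_3)$. Its $L$-function is a Hecke $L$-function that divides $L(s,\theta)$ with entire quotient. If $\theta$ has conductor at most $T_0$, we apply Lemma 4.1. Otherwise the explicit formula bounds the sum by $Y(\log X)^{O(1)}(Y^{-10^{-9}}+T_0^{-1})$. ∎

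### 5.3. Regular integers

Let $\gamma>0$ be a small absolute constant. We take $\eta\le\gamma^2$ small in terms of $\gamma$.

Call a prime $p$ of $n$ *useful* if it is large and, in case $F\ne K$, satisfies $p\equiv2\pmod3$. We say that $n\in\mathcal N$ is *regular* if the following two conditions hold.

- **(R1)** For each $\delta\in\Delta$ and each integer $0\le j\le L$, the number of primes of $n$ with $\delta_p=\delta$ and $h(p)\le j$ is within $\gamma^2L$ of $\kappa_\delta j$.
- **(R2)** Every element of $V_1^+$ or $V_1^-$ outside $\langle\xi,t\rangle$ ramifies at $\gamma L$ or more useful primes. If $\varepsilon^\pm$ is trivial, then $V_1^\pm\subset\langle\xi\rangle$.

Regularity depends only on the $1$-profile. Let $\nu(n)$ be the largest number of primes of $n$ whose levels lie in an interval of length $\eta L+1$. Condition (R1) gives $\nu(n)=O(\gamma^2L)$, with an absolute implied constant.

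**Proposition 5.3.** *For suitable absolute $\gamma$ and $\eta$,*
$$\sum_{n\le X\text{ not regular}}G(n)\,9^{\nu(n)}\ll X_\kappa(\log X)^{-c}.$$

*Proof.* In this proof, implied constants in exponents are absolute. Summing (5.1) over the possible intervals gives $\sum_{n\le X}G(n)81^{\nu(n)}\ll X_\kappa e^{O(\eta L)}$. By Cauchy–Schwarz, it suffices to prove the bound without the factor $9^{\nu(n)}$, with an exponent independent of $\eta$. We may also discard negligible sets of $n$.

For (R1), apply (5.1) to $G(n)e^{\pm\gamma^2\omega'(n)/2}$, where $\omega'(n)$ counts the primes in question. This shows that the $n$ failing (R1) have total weight $\ll LX_\kappa e^{-\gamma^4L/4}$.

For (R2), fix $\varepsilon\in\{\varepsilon^+,\varepsilon^-\}$. We sum over pairs $(n,v)$, where $n$ is not exceptional and $v\in V_1\setminus\langle\xi\rangle$ has character $\varepsilon$. Let $\omega_\delta(n)$ count the primes of $n$ with Frobenius $\delta$. The pairs are weighted as follows.

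- If $\varepsilon\ne\chi$, let $\delta'$ be the element with $\chi(\delta')=-1$ and $\varepsilon(\delta')=1$. Let $j(v)$ count the primes $p\equiv2\pmod3$ of $n$ at which $v$ ramifies. The weight is $G(n)(3/7)^{\omega_1(n)}3^{\omega_{\delta'}(n)}\gamma^{j(v)}$.
- If $\varepsilon=\chi$, so that $F=K$, let $j(v)$ count all the primes of $n$ at which $v$ ramifies. The weight is $G(n)\gamma^{j(v)}$.

Write $n=mn'$, where $m$ is the part of $n$ supported on the primes outside $S_0$ at which $v$ ramifies. By (3.2), these primes satisfy $\chi\varepsilon(\delta_p)=1$, and each $m$ arises from $O(2^{\omega(m)})$ classes $v$.

By (3.3), every prime $p$ of $n'$ has $v(\sigma_p)=0$. Since $v\notin\langle\xi\rangle$, Lemma 5.2 shows that this holds for one third of the large allowed primes with any given $\delta_p\in\ker\varepsilon$.

The total is thus $\ll\sum_mG_1(m)\max_v\sum_{n'\le X/m}G_{2,v}(n')$, for multiplicative functions $G_1$ and $G_{2,v}$. Apply (5.1) to the inner sum. Applying it again on dyadic ranges gives
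$$\sum_{m\le X}\frac{G_1(m)}{m\log(2X/m)}\ll\frac L{\log X}\exp\Big(\sum_{p\le X}\frac{G_1(p)}p\Big).$$
So the total is $\ll X(\log X)^{\kappa'-1+O(\eta)}$, where $\kappa'$ is the mean of $G_1+G_{2,v}$ on the large primes.

Suppose $\varepsilon\ne\chi$. The contribution to $\kappa'$ from $\delta$ is $\kappa_\delta$ times the following factor.

| $(\chi(\delta),\varepsilon(\delta))$ | $(1,1)$ | $(-1,1)$ | $(1,-1)$ | $(-1,-1)$ |
|---|---|---|---|---|
| factor | $\frac37(2+\frac13)=1$ | $3\cdot\frac13=1$ | $1$ | $1+2\gamma$ |

Hence $\kappa'\le\kappa+2\gamma$. If $n$ satisfies (R1) and $v$ violates (R2), then $j(v)\le\gamma L+\nu(n)\le2\gamma L$. This includes the case of trivial $\varepsilon$, where $j(v)=0$. Since $\kappa_{\delta'}\ge\kappa_1$, such a pair has weight at least
$$G(n)\exp\Big(L\big(\kappa_1\log\tfrac97-O(\gamma\log\tfrac1\gamma)\big)\Big).$$

Suppose instead that $\varepsilon=\chi$. Then $\kappa'\le\kappa+2\gamma-\frac23\kappa_1$, and a violating pair has weight at least $G(n)\gamma^{2\gamma L}$.

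In both cases, for small $\gamma$, the offending $n$ have total weight $\ll X_\kappa e^{-L/100}$. ∎

For a large prime $p$ of $n$, let $x_p$ be the functional $v\mapsto v(\tau_p)$. An eigenvector $v$ is unramified at $p$ exactly when $x_p(v)=0$, and we have $x_p(t)=1$.

If $n$ is regular and $p$ is useful, then $x_p$ vanishes on $V_1^+$ or on $V_1^-$. This follows from (3.2) when $F\neq K$, and from (R2) when $F=K$.

## 6. Twists of corank at least two are rare

In this section $\xi=0$, so $G=1$.

**Lemma 6.1.** *Let $\Pi$ be a regular $k$-profile with $k\le\eta L/500$. Let $v,w\in\overline V_k$ be linearly independent eigenvectors with $\varepsilon_v\varepsilon_w=\chi^{k-1}$. Then*
$$\sum_{n\in\Pi}\mathrm e(B_k(v,w))\ll X\exp\big(-(\log X)^{\eta/5}\big).$$

*Proof.* Lift $v$ and $w$ to eigenvectors spanning a plane $U\subset V_k$. Among the $9(k+1)$ smallest useful primes, choose $k+1$ at which $x_p|_U$ is the same.

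If $F=K$, then both vectors have character $\chi$, by (R2). In that case we change the lifts by multiples of $t$ so that the common functional is zero.

Whenever the common functional is zero, replace one of the chosen primes by the smallest useful prime $p$ with $x_p|_U\ne0$. Such a prime exists by (R2).

We now have primes $q_1,\dots,q_{k+1}$ whose functionals span a line in $U^*$. Change the basis so that this line annihilates $w$. For odd $k$, all vectors of $U$ are eigenvectors and $B_k$ is alternating. For even $k$, each $x_p$ vanishes on $v$ or on $w$, so at most an interchange is needed. In either case $B_k(v,w)$ changes at most by a sign.

We check the hypothesis on $v$ in Proposition 4.4(I). If a prime was replaced, then $v$ ramifies at exactly one $q_l$. If not, then $F\ne K$ and $\chi\varepsilon_v\ne1$, so $v$ takes both values $\pm1$ above every $q_l$.

Finally, $w$ ramifies at no more than $9(k+1)$ useful primes up to $\max q_l$. Since $9(k+1)+\nu(n)<\gamma L$, condition (R2) gives a prime $b$, far above every $q_l$, at which $w$ ramifies. Proposition 4.4 now applies. ∎

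*Proof of Theorem 1.4.* Let $D_k$ be the number of regular $n$ with $\dim\overline V_k\ge2$. Let $k$ be odd, with $k+1\le\eta L/500$, and consider a regular $k$-profile. Proportions below are understood up to errors whose total is negligible.

For each sign,
$$|\overline V_{k+1}^\pm|=\frac1{|\overline V_k^\pm|}\sum_{v,w\in\overline V_k^\pm}\mathrm e(B_k(v,w)).$$
There are fewer than $4|\overline V_k^\pm|$ linearly dependent pairs. By Lemma 6.1, the average of $|\overline V_{k+1}^\pm|$ over the profile is therefore at most $4$. So $\dim\overline V_{k+1}^\pm\ge2$ for a proportion at most $3/8$. Thus both dimensions are at most $1$ for a proportion at least $1/4$.

On a $(k+1)$-profile where both dimensions equal $1$, Lemma 6.1 shows that the pairing $B_{k+1}$ between the two lines is nonzero for a proportion $2/3$. For those $n$ we have $\overline V_{k+2}=0$. Hence
$$D_{k+2}\le\tfrac56D_k+\text{(negligible)}.$$

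Iterating gives $D_k\ll X(\log X)^{-c}$ for some $k$. By Lemma 3.2 and Proposition 5.3, the corank is at most $1$ for all but $O(X(\log X)^{-c})$ values of $n\le X$.

The corank is even exactly when the root number is $+1$, by [DD, Thm. 1.4]. The root numbers of $E_{d,n}$, and those of $E_{d,n^2}$, have sum $O(X^{1-c})$ over $n\le X$, by [ABS, §6]. The theorem follows. ∎

*Proof of Theorems 1.1 and 1.2(a).* If $f$ is reducible, then $C_n\simeq E_n$, and the points with $z=0$ correspond to $E_n[\pi]$. There is no other rational torsion unless $dn^2$ or $4dn^2$ is a cube. So, with $O(X^{1/3})$ exceptions, $f$ represents $n$ exactly when $E_n$ has positive rank. Now apply Theorems 1.4 and 1.5. The argument for $n^2$ is the same. ∎

## 7. The number of integers represented by an irreducible form

Now let $f$ be irreducible.

### 7.1. Irregular integers

**Lemma 7.1.** *The number of $n\le X$ that are represented by $f$ and are not regular is $O(X_\kappa(\log X)^{-c})$.*

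*Proof.* Let $\Pi\subset\mathcal L$ be any $1$-profile. We claim that $\xi\in V_2$ for a proportion $O(9^\nu3^{-u})$ of $\Pi$, up to errors whose total is negligible.

If $\Pi$ has no large prime, then $3^u\le|V_1^+|\ll3^\nu$, and the claim is trivial. Otherwise let $q$ be the smallest large prime, and put $U=V_1^+\cap\ker x_q$. Then $|U|\ge3^{u-1}$, and
$$1_{\xi\in V_2}\le\frac1{|U|}\sum_{w\in U}\mathrm e(B_1(\xi,w)).$$
Proposition 4.4(II) applies to each $w$ that ramifies at a prime far above $q$. The remaining $w$ are unramified outside $S_0$ and a fixed set of at most $2\nu$ primes, so there are $O(9^\nu)$ of them. This proves the claim.

Since $\min(1,3^{-u(n)})\le y_0^{u(n)}\ll G(n)$ on $\mathcal L$, the lemma follows from Lemma 3.3(c) and Proposition 5.3. ∎

### 7.2. The pairings are equidistributed

**Proposition 7.2.** *Fix $k$ and $s$. Let $\Pi$ run over the regular $k$-profiles with $\xi\in V_k$, and with $\dim\overline V_k\le s$ if $k>1$. On each $\Pi$, the form $B_k$ is equidistributed among the forms of type $k$ on $\overline V_k$, up to errors whose total is negligible.*

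*Proof.* We first find $k$ large primes $q_1,\dots,q_k$ of level at most $40\gamma^2L$, and a $\Delta$-stable lift $V\ni\xi$ of $\overline V_k$ that is unramified at them. By (R1), each $\delta$ is the Frobenius of at least $\gamma^2L$ large primes in this range.

If $F\ne K$, take primes with $\chi(q)=1$ and $\chi_d(q)=-1$, and use (3.2). If $F=K$, take $k$ primes at which $x_q|_{V_k}$ is the same, and let $V$ be its kernel. This is possible by the pigeonhole principle, and trivially so when $k=1$.

A nontrivial character of the space of forms of type $k$ has the shape $B\mapsto\mathrm e(B(\Lambda))$. Here $\Lambda\in V\otimes V$ is a nonzero $(-1)^k$-symmetric tensor of character $\chi^{k-1}$. We must show that its sum over $\Pi$ is small.

Suppose first that $\Lambda$ vanishes in $(V/\langle\xi\rangle)^{\otimes2}$. Then $B(\Lambda)=B(\xi,w)$ for an eigenvector $w\in V\setminus\langle\xi\rangle$ with $\varepsilon_\xi\varepsilon_w=\chi^{k-1}$. By (R1) and (R2), $w$ ramifies at a prime far above the $q_l$. Proposition 4.4(II) applies.

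Otherwise, $\Lambda$ is a nonzero bilinear form on $(V/\langle\xi\rangle)^*$. By (R2), the functionals $x_p$ at useful primes span this space, even after fewer than $\gamma L$ of them are removed. So we may choose useful primes $q_0$ and $b$, both far above $q_1,\dots,q_k$ and one far above the other, with $\Lambda(x_{q_0},x_b)\ne0$. By symmetry, we may assume that $b$ is the larger.

The functional $x_{q_0}$ vanishes on one of the two eigenspaces. So $V$ has a basis of eigenvectors $e_1,e_2,\dots$ with $x_{q_0}(e_1)=1$ and $x_{q_0}(e_i)=0$ for $i>1$. The diagonal coefficients of $\Lambda$ vanish, so
$$B(\Lambda)=B(e_1,w)+\sum_{i,j>1}\Lambda_{ij}B(e_i,e_j),\qquad w=2\sum_{j>1}\Lambda_{1j}e_j.$$
Here $w$ is an eigenvector, and $x_b(w)=2\Lambda(x_{q_0},x_b)\ne0$. Proposition 4.4(I) applies, with the primes $q_0,\dots,q_k$ and $b$. ∎

### 7.3. The probability that $\xi$ survives

Consider the following random process. Start with $U_1=U_1^+\oplus U_1^-$, of dimensions $s^+$ and $s^-$, and a nonzero vector $\xi\in U_1^+$. Let $U_{k+1}$ be the kernel of a uniformly random form of type $k$ on $U_k$.

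The parity of $\dim U_k$ is constant, and almost surely $\dim U_k\le1$ for large $k$. Let $\beta(s^+,s^-)$ be the probability that the process ends at $\langle\xi\rangle$.

**Lemma 7.3.** *(a) We have $\beta(s^+,s^-)\le3^{1-s^+}$. For each $\epsilon>0$ there are $s$ and $k$, independent of $s^\pm$, such that*
$$\Pr\big(\xi\in U_2,\text{ and either }\dim U_2>s\text{ or }\dim U_k\ge2\big)\le\epsilon\,3^{-s^+}.$$

*(b) We have $\beta(s,0)=2/(3^s-1)$ for odd $s$, and $\beta(s,0)=0$ for even $s$. Also $\beta(1,s)=3^s\beta(s+1,0)$.*

*Proof.* The probability that $\xi\in U_2$ is $3^{1-s^+}$. Given this event, $U_2^+/\langle\xi\rangle$ and $U_2^-$ are kernels of uniformly random alternating forms. Each has mean size less than $4$. So we may choose $s$ by Markov's inequality, and then choose $k$. This proves (a).

When $s^-=0$ and $s^+$ is odd, the final line is uniformly distributed, by symmetry. This gives $\beta(s,0)$.

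Next, start from $(s+1,0)$ and condition on $\xi\in U_2$, an event of probability $3^{-s}$. Then $U_2/\langle\xi\rangle$ is distributed as it is when we start from $(1,s)$. In the latter process, an even step and the following odd step together choose a uniformly random alternating form on $\langle\xi\rangle\oplus U^-$. The vector $\xi$ survives both steps exactly when it lies in the kernel of this form, and the new space is then that kernel. The two processes therefore agree for as long as $\xi$ survives. ∎

For regular $n\in\mathcal L$, put $s^\pm(n)=\dim\overline V_1^\pm$. Given $\epsilon>0$, choose $s$ and $k$ as in Lemma 7.3(a), and take $k_0=k$ in §4.2.

By Proposition 7.2, on each regular $1$-profile in $\mathcal L$ the spaces $\overline V_2,\dots,\overline V_k$ follow the random process, stopped if $\xi$ is lost or if $\dim\overline V_2>s$. Combining this with Lemmas 3.3(c), 7.1 and 7.3(a), we obtain
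$$N_f(X)=\sum_{n\in\mathcal L\text{ regular}}\Big(\beta(s^+(n),s^-(n))+O\big(\epsilon\min(1,3^{-u(n)})\big)\Big)+O_\epsilon\big(X_\kappa(\log X)^{-c}\big).\tag{7.1}$$

### 7.4. Cyclic and pure forms

*Proof of Theorem 1.2(b).* In the cyclic case, (R2) gives $s^+=1$. Since $t\in V_1^-$, we have $s^-=-u$, and this is $\gg L$ by (R1). By Lemma 7.3(b), $\beta=\frac23+o(1)$ for even $u$, and $\beta=0$ for odd $u$.

Proposition 5.3 allows us to restore the irregular $n$ to the resulting sum in (7.1). Since $\kappa(-1)=0$, Lemma 5.1 gives
$$N_f(X)\sim\tfrac13\big(T(X,1)+T(X,-1)\big)\sim\tfrac13T(X,1).\tag{7.2}$$

In the pure case, $s^-=0$ and $t\in V_1^+$, so $s^+=u-1\gg L$. Hence $\beta\sim6\cdot3^{-u}$ for even $u$, and $\beta=0$ for odd $u$. Since $\kappa(-\frac13)=0$, we get
$$N_f(X)\sim3\big(T(X,\tfrac13)+T(X,-\tfrac13)\big)\sim3\,T(X,\tfrac13).$$

In both cases $\kappa=\frac13$, and Lemma 5.1 completes the proof. ∎

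### 7.5. Generic forms

Now let $F\ne K$, so that $s^+-s^-=u$. Let $A_u(X)$ be the number of $n\le X$ in $\mathcal L$ with $u(n)=u$. It is the coefficient of $y^u$ in $T(X,y)$.

On the circle $y=y_0e^{i\theta}$, we have
$$\kappa(y)=\kappa-\frac{1-\cos\theta}{2\sqrt3}.$$
Cauchy's formula, Lemma 5.1 and Laplace's method give
$$A_u(X)\ll3^{u/2}\frac{X_\kappa}{\sqrt L}\ \text{ uniformly in }u,\qquad A_u(X)\sim C_0\,3^{u/2}\frac{X_\kappa}{\sqrt L}\ \text{ for fixed }u,\tag{7.3}$$
where $C_0>0$ is independent of $u$.

Let $\alpha_u(s)$ be the limit, as $j\to\infty$, of the probability that a uniformly random linear map $\mathbb F_3^{j+u-1}\to\mathbb F_3^j$ has kernel of dimension $s-1$. It is classical that these limits exist and that $\alpha_1(1)>0$.

**Lemma 7.4.** *For fixed $u$ and $s$, the number of regular $n\in\mathcal L$ with $u(n)=u$ and $s^+(n)=s$ is $(\alpha_u(s)+o(1))A_u(X)$.*

*Proof.* Write $n=n_0p_1\cdots p_j$, where $p_1<\dots<p_j$ are the large primes of $n$ with $\chi(p)=-1$ and $\chi_d(p)=1$. Let $U\subset H^1(P_{S(n_0)},\mathbb F_3)^+$ consist of the classes that satisfy the local conditions for $n$ above $S(n_0)$. By (3.2) and (3.3),
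$$V_1^+=\{v\in U:v(\sigma_{p_i})=0\text{ for all }i\}.$$

The Greenberg–Wiles formula gives $\dim U=u+j+\dim U'$, where $U'$ consists of the elements of $V_1^-$ unramified at every $p_i$. The $p_i$ are the only useful primes at which $V_1^-$ can ramify. So $U'=0$ for regular $n$.

The space $U$ and the number $u(n)$ are determined by $n_0$, by $j$, and by the classes of the $p_i$ in $\mathbb Q_\ell^\times/\mathbb Q_\ell^{\times3}$ for $\ell\in S(n_0)$. Call these data *good* if:

- $n_0$ is not exceptional and has at most $L^2$ distinct prime factors;
- $L/10\le j\le L$;
- $u(n)=u$, $\xi\in U$ and $\dim U=u+j$.

Every regular, non-exceptional $n$ counted by $A_u(X)$ has good data. By Lemma 5.2, Proposition 5.3 and (7.3), we may therefore count instead all $n\le X$ in $\mathcal L$ with good data, at a cost of $o(A_u(X))$.

Given good data, the condition $n\in\mathcal L$ says that $\xi(\sigma_{p_i})=0$ for all $i$. The local classes of $p_i$ are determined by the values on $\sigma_{p_i}$ of the $\Delta$-invariant elements of $H^1(P_{S(n_0)},\mathbb F_3)$. These lie in a different eigenspace from $U$.

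With $n/p_i$ fixed, the prime $p_i$ ranges over an interval. By Lemma 5.2, among the allowed primes in this interval with the given $\delta_p$ and local classes, the functional $v\mapsto v(\sigma_{p_i})$ is equidistributed in $(U/\langle\xi\rangle)^*$, up to sign. The error is
$$\ll3^{O(L^2)}\frac{X}{n/p_i}\exp\big(-(\log X)^{\eta/3}\big).$$
Its sum over $n/p_i$, $i$ and the local classes is negligible.

We may thus replace the $j$ functionals, one at a time, by independent uniform ones. Their common kernel is $V_1^+/\langle\xi\rangle$, and the lemma follows. ∎

*Proof of Theorem 1.2(c).* By (7.3) and Lemma 7.3(a), the terms of (7.1) with a given $u$ contribute $O(3^{-|u|/2}X_\kappa/\sqrt L)$. For fixed $u$, the terms with $s^+>s$ contribute $O(3^{-s}A_u(X))$. We may therefore apply Lemma 7.4 termwise and let $\epsilon\to0$. This gives
$$N_f(X)\sim c_f\frac{X_\kappa}{\sqrt L},\qquad c_f=C_0\sum_{u\in\mathbb Z}3^{u/2}\sum_{s\ge\max(1,u)}\alpha_u(s)\,\beta(s,s-u).$$
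The term $u=s=1$ is positive, so $c_f>0$. Finally, $1-\kappa=(4-\sqrt3)/6$. ∎

*Proof of Theorem 1.3.* A reducible form represents every $n$ locally, so this case is Theorem 1.2(a). For an irreducible form, the number of locally represented $n\le X$ is $T(X,1)$. The cyclic case is then (7.2). In the remaining cases, Lemma 5.1 gives $T(X,1)\asymp X/(\log X)^{1/3}$, and both $2/3$ and $(4-\sqrt3)/6$ exceed $1/3$. ∎
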